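\documentclass[11pt]{article}
\usepackage{amssymb}
\usepackage{latexsym}
\usepackage{amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\cinf}{C^{\infty}}
\newcommand{\Sing}{{\rm Sing}}
\newcommand{\pr}{{\rm pr}}
\newcommand{\su}{\mathfrak{su}(2)}
\newcommand{\cU}{{\cal U}}
\def\qed{\hfill\rule{2.3mm}{2.3mm}\medskip}
\newcommand{\pf}{\noindent{\it Proof: }}

\begin{document}

\title{\bf Generic Poisson structures and Lie algebroids\\
with infinitely many stable singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We describe a Newhouse phenomenon for the singular points of smooth Poisson
structures. On every manifold of dimension at least 3, there is a non-empty open
set of Poisson structures whose generic element has infinitely many circles of
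stable singular points inside a fixed ball. Every element of this set has a
singular point which is neither finitely determined nor analytic in any
coordinates. The proof relies on the return map of the modular vector field and
on normal hyperbolicity. We obtain a similar result for Lie algebroids, with
isolated singular points. As an application, we show that the topological type of
the singular set of a Poisson structure cannot always be made stable by a small
perturbation.
\end{abstract}

\section{Introduction and main results}

Let $M$ be a smooth $n$-dimensional manifold, and let ${\cal P}(M)$ be the set of
{\sl Poisson structures} on $M$, that is, of smooth bivector fields $\pi$ with
$[\pi,\pi]=0$. The {\sl $C^r$-topology} is that of uniform convergence on compact
sets of the derivatives up to order $r$. In the $\cinf$-topology, ${\cal P}(M)$
is closed in a Fr\'echet space, so it is a Baire space. A subset of an open set of
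${\cal P}(M)$ is {\sl residual} if it contains a countable intersection of
$\cinf$-open dense subsets. The same terms are used for Lie algebroid structures
on a given vector bundle.

The {\sl singular set} $\Sing(\pi)$ is the set of zeros of $\pi$. The singular
points of a Lie algebroid are the zeros of its anchor. A singular point $x$ is
{\sl stable} if, given a neighborhood of $x$, all sufficiently $C^2$-close
structures have a singular point in that neighborhood. The basic criterion is the
following.

\begin{thm}{\rm (\cite{CF10}, \cite{DW06})}\label{known}
Let $\mathfrak g$ be the isotropy Lie algebra at a singular point $x$. For a
Poisson structure, $x$ is stable if $H^2(\mathfrak g,\R)=0$. For a Lie algebroid,
$x$ is stable if $H^1(\mathfrak g,T_xM)=0$.
\end{thm}

Dufour and Wade \cite{DW06} extended this criterion to singular points of any
finite order. Building on work of Camacho and Lins Neto \cite{CL82}, they also
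showed that stable points of arbitrarily high order exist in dimension 3. Their
method has since been carried over to higher Lie algebroids, Courant algebroids
and Dirac structures \cite{Si22,SZ23}. Each of these results recognizes a stable
point from a finite jet.

Behind such criteria lies the hope of describing the singular points of a
{\it generic} Poisson structure. Can every Poisson structure be perturbed so that
its singular set has locally finitely many components, and each of its singular
germs is determined by a finite jet? For $n=2$ the Jacobi identity is empty, and
the answer is yes by transversality (see \cite{R02}). For $n\geq 3$,
transversality is not available. Still, the classification of Dufour and
Zhitomirskii \cite{DZh01} in dimension 3 follows the pattern of singularity
theory, with stable models, bifurcations, and some leftover degenerations of
infinite codimension.

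Our first result answers the question negatively in all dimensions $n\geq3$.
Degenerations of infinite codimension cannot be avoided, and they produce
infinitely many stable singularities.

\begin{thm}\label{main}
Let $n\geq 3$ and let $B\subset M$ be a closed $n$-dimensional ball. There is a
non-empty $C^2$-open set $\cU\subset{\cal P}(M)$ with the following properties.

\smallskip
\noindent{\bf a)} For all $\pi$ in a residual subset of $\cU$, the set
$\Sing(\pi)$ has infinitely many connected components contained in $B$ which are
circles of stable singular points. The isotropy Lie algebras of these points
satisfy $H^2(\mathfrak g,\R)=0$.

\smallskip
\noindent{\bf b)} Every $\pi\in\cU$ has a singular point in $B$ at which its germ
is not isomorphic to any real analytic germ. This germ is not determined by its
Taylor series, and in particular it is not finitely determined.
\end{thm}

Thus the singular set of a generic Poisson structure need not admit a locally
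finite stratification. The holonomy of regular foliations already obstructs the
density of analytic structures, by Haefliger's theorem \cite{Ha58}. That
obstruction is global, and it says nothing about the germs or about the singular
set. To our knowledge, neither statement of Theorem \ref{main} was known in any
dimension.

For Lie algebroids, the infinitely many singularities can be isolated points.
Recall that a section is {\sl flat} at a point if its Taylor series there is zero.

\begin{thm}\label{alg}
Let $n\geq 1$ and let $B\subset M$ be a closed $n$-dimensional ball. There is a
non-empty $C^2$-open set ${\cal A}$ of Lie algebroid structures on $M\times\R^8$
with the following properties.

\smallskip
\noindent{\bf a)} Every element of a residual subset of $\cal A$ has infinitely
many isolated stable singular points in $B$.

\smallskip
\noindent{\bf b)} For every element of $\cal A$, there is a point of $B$ at which
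the anchor is flat, but near which it does not vanish identically.
\end{thm}

The idea of the proof of Theorem \ref{main} is as follows. We start from a Poisson
structure which vanishes on a torus. Near this torus, any close Poisson structure
is described by a vector field $V$ and by the return map $P$ of the modular flow,
and $P$ preserves $V$. We arrange that $P$ is always the identity on some open
set, but never everywhere. At the boundary of that open set, $V$ must have a zero
of infinite multiplicity. Inside it, $V$ can be changed at will, so the zero can
be split into any number of non-degenerate ones.

Several ingredients are classical. The reduction to a vector field is Kupka's
phenomenon \cite{Ku64}, in the form used in \cite{DZh01}; see \cite{BD04} for
circles of zeros of Poisson structures. One-sided holonomy is Haefliger's device
\cite{Ha58}. Lemma \ref{flat} below is in the spirit of Kopell's work on commuting
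diffeomorphisms \cite{Ko70}, and the final Baire argument is that of Newhouse
\cite{Ne74}.

The two theorems are proved in Section \ref{proofs}. Section \ref{examples}
illustrates them in low dimensions, and Section \ref{application} deals with
topological stability.

\section{Proofs of the main theorems}\label{proofs}

\subsection{The model}

Set $m=n-2$ and fix real numbers with
$$0<\lambda_1<\dots<\lambda_m<2\lambda_1,\qquad \lambda_1+\dots+\lambda_m=1.$$
On $S^1\times\R^m$, with coordinates $(s,u)$ and flat distance $d$, consider
$$E=\sum_i\lambda_iu_i\,\partial_{u_i}.$$
Each $u\neq0$ is uniquely of the form
$(e^{\lambda_1\rho}\omega_1,\dots,e^{\lambda_m\rho}\omega_m)$ with $|\omega|=1$.
This identifies $\{u\ne0\}$ with $\R\times Q$, where $Q=S^1\times S^{m-1}$, and
then $E=\partial_\rho$. The tube $T_k=\{\rho\leq k\}\cup\{u=0\}$ is the product of
$S^1$ with a solid ellipsoid.

Fix a Riemannian metric on $Q$ and a point $q_*=(s_*,\omega_*)\in Q$. Put
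$$D=S^1\times\{\omega\in S^{m-1}:\ \langle\omega,\omega_*\rangle\leq-1/2\}.$$

\begin{lemma}\label{cover}
There are vector fields $Y_1,\dots,Y_\ell$ on $Q$, vanishing near $q_*$, and
compact sets $D_j\subset D$, such that the time-one maps $g_j$ of the $Y_j$ satisfy
$$\|Dg_j\|<1\ \mbox{ on }D_j,\qquad D\subset\bigcup_j g_j({\rm int}\,D_j).$$
\end{lemma}

\pf Given $q\in D$, take normal coordinates at $q$ and a point
$q'\in{\rm int}\,D$ very close to $q$. The homothety of ratio $1/2$ sending $q'$
to $q$ is the time-one map of an affine vector field. Cut this field off outside a
small neighborhood of $q$. Its time-one map contracts a compact neighborhood of
$q'$, contained in $D$, onto a neighborhood of $q$. Finitely many such images
cover $D$. \qed

Choose a function $y(s)\not\equiv0$ on $S^1$ which vanishes near $s_*$ and
satisfies $|y'|<1/2$. Let $Y^\rho$ be a smooth family of vector fields on $Q$, all
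vanishing on a fixed neighborhood of $q_*$, such that
$$Y^\rho=\begin{cases}
y(s)\,\partial_s&\mbox{for }\rho\leq 4+\frac13,\\
Y_j&\mbox{for }|\rho-4-j|\leq\frac13,\quad j=1,\dots,\ell,\\
0&\mbox{for }\rho\geq \ell+5.\end{cases}$$
Let $\theta$ be a second angular variable. Choose $b(\theta)\geq0$ of integral 1,
vanishing near $\theta=0$, and set
$$W=\partial_\theta+b(\theta)Y^\rho .$$

We now place these objects in $\R^n=\R^2\times\R^m$. Let $(R,\theta)$ be polar
coordinates on $\R^2$, so that $\{R>0\}=S^1\times H$ with
$H=(0,\infty)\times\R^m$. Embed $T_{\ell+6}$ in $H$ so that the trajectory
$\{q=q_*\}$ of $E$ can be prolonged, outside the tube, by an embedded arc ending
at $R=0$. We take the last part of the arc parallel to the $R$-axis. Extend $E$
near this arc to a non-vanishing vector field which is tangent to the arc and
equals $-R^{-1}\partial_R$ near its end. Outside the tube, put
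$W=\partial_\theta$. Near the end of the arc, $W\wedge E$ is the standard bivector
of $\R^2$, so it extends smoothly across $R=0$.

By rotating the part $\rho\geq-1$ of the prolonged trajectory, we get a closed
disc $\Delta$. The bracket $[E,W]=b\,\partial_\rho Y^\rho$ vanishes near the
compact set
$$K=(S^1\times T_4)\ \cup\ (\{0\}\times T_{\ell+5})\ \cup\
\bigcup_{j}\big(S^1\times\{\rho=4+j\}\big)\ \cup\ \Delta .$$
So $W\wedge E$ is Poisson near $K$, of rank at most 2. Any multiple of such a
structure by a function is again Poisson. We define
$$\pi_0=\chi\, W\wedge E,$$
where $\chi$ equals 1 near $K$ and is supported in a small neighborhood of $K$.
Identifying $\R^n$ with the interior of $B$, we view $\pi_0$ as a Poisson
structure on $M$.

From now on, $\pi$ belongs to a $C^2$-neighborhood $\cU_0$ of $\pi_0$ in
${\cal P}(M)$. We will shrink $\cU_0$ finitely many times, always by conditions on
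$\pi|_B$.

\subsection{The return map of the modular flow}

Write $X_f=\pi(df,\cdot)$. Near $S^1\times T_4$, use the volume form
$\mu=d\theta\wedge ds\wedge du$. The {\sl modular vector field} $Z$ of $\pi$ is
defined by $Z(f)={\rm div}_\mu X_f$. It preserves $\pi$ and $\mu$, and it is
tangent to the leaves wherever the rank is locally constant (see \cite{We97}). It
is $C^1$-close to the modular vector field of $\pi_0$, which is
$$Z_0=\partial_\theta+b(\theta)\big(y(s)\partial_s-y'(s)E\big).$$

We identify $T_k$ with $\{0\}\times T_k$, inside the hypersurface
$\Sigma=\{\theta=0\}$. During one turn of $Z_0$, the function $\rho$ varies by
less than $1/2$. Hence, for $k=1,2$, a trajectory of $Z$ starting in
$S^1\times T_k$ makes a full turn in either direction inside $S^1\times T_{k+1}$.
In particular, $Z$ has a first return map
$$P:T_2\longrightarrow T_3,\qquad P(T_1)\subset T_2 .$$

Let $(t,x)$ denote the point reached from $x\in\Sigma$ after time $t$ along $Z$.
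In these local coordinates $Z=\partial_t$, and $\pi$ does not depend on $t$.
Therefore
\begin{equation}\label{form}
\pi=\partial_t\wedge V+\sigma,
\end{equation}
where $V$ is a vector field and $\sigma$ a bivector field on $T_4$. Along $\Sigma$
we have $V=X_t=X_\theta/Z(\theta)$, so $V$ is $C^1$-close to $E$. With
$\nu=(i_Z\mu)|_\Sigma$, we have
\begin{equation}\label{rel}
{\cal L}_V\sigma=0,\qquad {\rm div}_\nu V=1,\qquad P^*\nu=\nu .
\end{equation}
Indeed, $X_t$ preserves $\pi$, its divergence is $Z(t)=1$, and $Z$ preserves
$i_Z\mu$. After one turn, the coordinates change by
$(t,x)\mapsto(t-\tau(x),P(x))$, where $\tau$ is the return time. Consequently,
\begin{equation}\label{commute}
\mbox{if }\sigma=0\mbox{ on }T_3,\mbox{ then }P_*V=V.
\end{equation}

Let $\varphi_t$ be the flow of $V$. Its backward flow preserves $T_1$, $T_2$ and
$T_3$. Fix numbers $a<\lambda_1$ and $L$ with
$$\lambda_m<L<2a .$$
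We may assume that $\|DV\|\leq L$ on $T_3$. The circle $\{u=0\}$ is normally
hyperbolic for $E$. The persistence theorem for such manifolds and their strong
unstable laminations (\cite{HPS77}, Theorem 4.1) gives the following facts, when
$V$ is sufficiently $C^1$-close to $E$.

\smallskip
\noindent$\bullet$ The points whose full trajectory stays in $T_3$ form a $C^1$
circle $C$, close to $\{u=0\}$.

\noindent$\bullet$ There is a continuous retraction $\pr:T_3\to C$ commuting with
the backward flow. Each fiber is the graph $s=\psi(u)$ of a
$\frac1{10}$-Lipschitz map, defined on the whole ellipsoid.

\noindent$\bullet$ If $\pr(x)=\pr(z)$, then
$d(\varphi_{-t}x,\varphi_{-t}z)=O(e^{-at})$ as $t\to+\infty$.

\smallskip
\noindent In particular, $\pr$ maps each circle $\{u={\rm const}\}$
homeomorphically onto $C$, so it is an open map.

\begin{lemma}\label{cont}
Let $x$ and $z$ lie in the same fiber of $\pr$.

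\noindent{\bf a)} If $\sigma$ vanishes near $z$, then $\sigma(x)=0$.

\noindent{\bf b)} Assume that $\sigma=0$ on $T_3$ and that $x,z\in T_1$. If
$P(z)=z$ and $DP(z)={\rm Id}$, then $P(x)=x$.
\end{lemma}

\pf a) By (\ref{rel}), $\sigma$ vanishes near $\varphi_{-t}z$ for all $t\ge 0$.
Taylor's formula gives $|\sigma(\varphi_{-t}x)|=O(e^{-kat})$ for every $k$. On the
other hand, $|\sigma(x)|\leq e^{2Lt}|\sigma(\varphi_{-t}x)|$. Take $k=4$ and let
$t\to+\infty$.

b) By (\ref{commute}), $P$ commutes with the backward flow. So it has the 1-jet of
the identity at $\varphi_{-t}z$, and
$d(P\varphi_{-t}x,\varphi_{-t}x)=O(e^{-2at})$. Hence
$$d(Px,x)\leq e^{Lt}\,d(\varphi_{-t}Px,\varphi_{-t}x)=O(e^{(L-2a)t}),$$
which tends to $0$. \qed

The next lemma says that a perturbation cannot increase the rank near the torus.

\begin{lemma}\label{rank}
The bivector field $\sigma$ vanishes on $T_3$.
\end{lemma}

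\pf For each $j$, consider the following loop in the $(\theta,\rho)$-cylinder. It
starts at $(0,1)$, follows $\theta=0$ up to $\rho=4+j$, turns once around the
circle $\rho=4+j$, and comes back along $\theta=0$. Over this loop we have
$\{\theta,\rho\}\neq0$. So $X_\theta$ and $X_\rho$ span a plane field transverse
to the fibers $Q$. The bivector $\pi$ is the sum of a bivector of rank 2 in this
plane field and of a bivector $\pi_Q$ tangent to the fibers, the Dirac bracket.

We lift the loop using $X_\theta$ along $\theta=0$, and $X_\rho$ along the circle.
This transport preserves $\pi_Q$. Indeed, any two functions on a fiber extend
locally to first integrals $F,G$ of $X_\theta$. For such functions
$\pi_Q(dF,dG)=\{F,G\}$, and this is again a first integral of $X_\theta$ by the
Jacobi identity. The same argument applies to $X_\rho$.

We obtain diffeomorphisms $g_j'$ of the fiber $Q$ over $(0,1)$ which preserve
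$\pi_Q$. For $\pi=\pi_0$ they are the $g_j$, and in general they are $C^1$-close
to the $g_j$. By Lemma \ref{cover}, $D\subset\bigcup g_j'(D_j)$ and
$\|Dg_j'\|\leq c<1$ on $D_j$. Hence
$$\max_D|\pi_Q|\leq c^2\max_D|\pi_Q|,$$
and $\pi_Q=0$ on $D$.

Thus $\pi$ has rank 2 along $D$. The flows of $X_\theta$ and $Z$ preserve the
rank. So $\pi$ has rank 2 on an open subset of $M$ containing the circle
$$\Theta=\{\theta=0,\ \rho=1,\ \omega=-\omega_*\}.$$
On this open set $Z=\partial_t$ is tangent to the 2-dimensional leaves, which
means that $\sigma=0$ in (\ref{form}). Since $\Theta$ meets every fiber of $\pr$,
Lemma \ref{cont} a) concludes the proof. \qed

From now on $\pi=\partial_t\wedge V$, and $P$ preserves $V$. In particular
$P(C)\subset C$, because $P$ sends a full trajectory in $C$ to a full trajectory
in $T_2$.

\begin{lemma}\label{disc}
The map $P$ is the identity on a non-empty open subset of $T_1$, but it is not the
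identity on $C$.
\end{lemma}

\pf For $\pi_0$, the restriction of $P$ to $\{u=0\}$ is the time-one map of
$y\partial_s$. It moves some point, and the second claim follows by continuity.

Let $x_*\in\Sigma$ be the point with $\rho=0$ and $q=q_*$. The disc $\Delta$ lies
in a leaf of $\pi_0$, and $\pi_0$ has rank 2 near $\Delta$. So a neighborhood of
$\Delta$ is the product of a slightly larger disc with a small $m$-ball, and the
leaves of $\pi_0$ are horizontal. Take coordinates $w_1,w_2$ on the disc, with
convex image.

The vector fields $X_{w_1},X_{w_2}$ of $\pi$ span an almost horizontal plane
field. By lifting segments, we join every point near $\Delta$ to the vertical ball
through $x_*$, inside a leaf of $\pi$. We may assume that this ball lies in
$S^1\times T_1$, where $\pi$ has rank at most 2 by Lemma \ref{rank}. Hence $\pi$
has rank 2 on a fixed neighborhood of $\Delta$. There its leaves are almost
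horizontal, so those passing near $x_*$ contain graphs over $\Delta$.

The circle $S^1\times\{x_*\}$ is a trajectory of $Z_0$ in the interior of
$\Delta$. For $x\in\Sigma$ near $x_*$, the trajectory of $Z$ from $x$ to $P(x)$
stays near this circle and is tangent to the leaves. So $x$ and $P(x)$ lie on the
same graph. Near $x_*$, this graph meets $\Sigma$ along a single trajectory of
$V$. Therefore $P(x)=\varphi_{\kappa(x)}(x)$ for a smooth function $\kappa$.

The relation $P_*V=V$ gives $V(\kappa)=0$. Then $P$ is the time-one map of
$\kappa V$, whose divergence is $\kappa$, so $P^*\nu=e^{\kappa}\nu$. By
(\ref{rel}), $\kappa=0$. \qed

\subsection{A zero of infinite multiplicity}

Write $V=V^s\partial_s+V^u$. Since $V$ is $C^1$-close to $E$, the equation $V^u=0$
defines in $T_3$ a smooth graph $u=\gamma(s)$, close to $\{u=0\}$, with
$|\gamma'|\leq\frac1{10}$. Set
$$f(s)=V^s(s,\gamma(s)).$$
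Near this graph, $(s,v)$ with $v=V^u$ is a coordinate system, and
$V^s=f(s)+O(|v|)$. The zeros of $V$ are the points $(s,\gamma(s))$ with $f(s)=0$.
Such a zero is non-degenerate if and only if $f'(s)\neq0$.

Let $O$ be the set of points of $C$ near which $P$ is the identity of $T_1$. By
Lemma \ref{cont} b), if $P$ is the identity on an open set $N\subset T_1$, then it
is the identity on the open subset $T_1\cap\pr^{-1}(\pr N)$ of $T_1$. Together
with Lemma \ref{disc}, this shows that
\begin{equation}\label{O}
\emptyset\neq O\neq C,\qquad P={\rm Id}\ \mbox{ on }\ T_1\cap\pr^{-1}(O).
\end{equation}
Choose a connected component $J$ of $O$ and an endpoint $p$ of $J$. The set $O$ is
invariant under the flow of $V$, so $V(p)=0$. Thus $p=(s_0,\gamma(s_0))$ for some
$s_0$.

\begin{lemma}\label{flat}
The function $f$ is flat at $s_0$.
\end{lemma}

\pf Suppose it is not. Then there is an integer $k$ such that, near $p$,
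$$|V(x)|\geq {\rm const}\cdot d(x,p)^k .$$
So each of the two sides of $p$ in $C$ lies on a trajectory of $V$. Let $\Gamma$
be one of these trajectories.

The point $p$ is in the closure of an open set on which $P={\rm Id}$. Hence $P$
has the Taylor series of the identity at $p$. Since $P(C)\subset C$, it sends the
points of $\Gamma$ near $p$ into $\Gamma$. As $P$ commutes with the flow, there is
a constant $t_0$ with $P=\varphi_{t_0}$ on $\Gamma$. For $c\in\Gamma$ near $p$,
the arc of $C$ from $c$ to $P(c)$ has length at least $|t_0|e^{-L|t_0|}|V(c)|$. If
$t_0\neq0$, we get $d(Pc,c)\geq{\rm const}\cdot d(c,p)^k$, a contradiction.
Therefore $P$ fixes $\Gamma$ pointwise.

Now take $c\in\Gamma$ and put $A(t)=DP(\varphi_tc)-{\rm Id}$. This matrix is
bounded for $t\in\R$, and
$$A(t)=D\varphi_t(c)\,A(0)\,D\varphi_t(c)^{-1},\qquad
\dot A=[DV(\varphi_tc),A].$$
At one end of $\Gamma$ we have $\varphi_tc\to p$, so $A(t)\to0$. Since the $A(t)$
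are conjugate to each other, ${\rm tr}\,A(t)^2=0$ for all $t$.

Let $\varepsilon$ be the $C^1$-distance from $V$ to $E$, let
$\alpha=\sup_t\|A(t)\|$, and put $\lambda_0=0$. In the coordinates $(s,u)$,
$$\dot A_{ij}=(\lambda_i-\lambda_j)A_{ij}+O(\varepsilon\alpha).$$
For $i\ne j$ we have $\lambda_i\neq\lambda_j$, so a solution which is bounded on
all of $\R$ satisfies $A_{ij}=O(\varepsilon\alpha)$. The equation
$$\sum_iA_{ii}^2=-\sum_{i\neq j}A_{ij}A_{ji}$$
gives the same bound for the diagonal entries. The implied constants depend only
on the $\lambda_i$. For $\cU_0$ small enough we obtain $\alpha\leq\alpha/2$, that
is, $A=0$.

So $P$ has the 1-jet of the identity at all points of a neighborhood of $p$ in
$C$. By Lemma \ref{cont} b), $P$ is the identity near $p$ in $T_1$. This
contradicts $p\notin O$. \qed

\subsection{Creation of singular circles}

A {\sl simple circle} of $\pi\in\cU_0$ is the closed trajectory of $Z$ through a
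non-degenerate zero of $V$ which is fixed by $P$. It is open and closed in
$\Sing(\pi)$.

\begin{prop}\label{insert}
Let $\pi\in\cU_0$, and let $h:[0,1]\to\R$ be a smooth function with
$h(0)h(1)\neq0$. Every $\cinf$-neighborhood of $\pi$ contains a Poisson structure
$\pi'$ such that $\Sing(\pi')$ has a compact open subset homeomorphic to
$S^1\times h^{-1}(0)$. Moreover, each simple zero of $h$ gives a simple circle of
$\pi'$.
\end{prop}

\pf For small $\eta>0$, consider the two intervals and the two open sets
$$I^\pm=\{\eta<\pm(s-s_0)<2\eta\},\qquad
\Omega^\pm=\{s\in I^\pm,\ |u-\gamma(s)|<\eta\}.$$
The fiber of $\pr$ through $p$ is a graph $s=\psi(u)$, and both $\psi$ and
$\gamma$ are $\frac1{10}$-Lipschitz. So $|\psi(u)-s_0|<\eta$ on $\Omega^\pm$, and
the sets $\Omega^+$ and $\Omega^-$ lie on opposite sides of this fiber. For small
$\eta$, one of them is therefore mapped into $J$ by $\pr$. Call it $\Omega$, and
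call $I$ the corresponding interval. By (\ref{O}), $P$ is the identity on
$\Omega$.

Let $\Psi(\theta,x)$ be the point with angle $\theta$ on the trajectory of $Z$
issued from $x$. This is a local diffeomorphism on $[0,2\pi]\times T_1$,
independent of $\eta$, and it induces an embedding of $S^1\times\Omega$. Given a
vector field $\xi$ with compact support in $\Omega$, set
$$\pi'=\pi+Z\wedge\Psi_*\xi .$$
In the coordinates $(t,x)$ on $\Psi(S^1\times\Omega)$, we have
$\pi'=\partial_t\wedge(V+\xi)$. So $\pi'$ is a Poisson structure on $M$. It tends
to $\pi$ when $\xi$ tends to $0$ in the $\cinf$-topology.

Fix a function $\beta$ with compact support in $(1,2)$, equal to 1 on
$[\frac43,\frac53]$. Fix also a function $\zeta$ with compact support in the open
unit ball of $\R^m$, with $\zeta(0)=1$. Let $\tilde h$ have compact support in
$I$, and agree with an affine reparametrization of $h$ on the middle third of $I$.
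We take
$$\xi=\Big(\delta\,\tilde h(s)-\beta\Big(\frac{|s-s_0|}\eta\Big)f(s)\Big)\,
\zeta\Big(\frac{u-\gamma(s)}\eta\Big)\,\partial_s .$$
By Lemma \ref{flat}, the term containing $f$ tends to $0$ with all its derivatives
as $\eta\to0$. Choosing first $\eta$ and then $\delta>0$ small, we make $\pi'$ as
close to $\pi$ as we wish. In particular $\pi'\in\cU_0$.

The zeros of $V+\xi$ still lie on the graph of $\gamma$. Over the middle third of
$I$, the function $f$ has been replaced by $\delta\tilde h$. This gives the
required subset of $\Sing(\pi')$.

A simple zero of $h$ gives a circle $\Psi(S^1\times\{x\})$ which is a component of
$\Sing(\pi')$, and the derivative of $\pi'$ at $x$ is injective on $T_x\Sigma$.
Hence $x$ is a non-degenerate zero of the vector field attached to $\pi'$ by
(\ref{form}). The modular flow of $\pi'$ preserves $\Sing(\pi')$, so the circle is
one of its trajectories. It is therefore a simple circle of $\pi'$. \qed

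\noindent{\bf Proof of Theorem \ref{main}:}

\noindent Let $\cU_N$ be the set of $\pi\in\cU_0$ having at least $N$ simple
circles. By Proposition \ref{insert}, it is $\cinf$-dense in $\cU_0$.

It is also $C^2$-open. Indeed, let $x$ be a non-degenerate zero of $V$ fixed by
$P$. For a close Poisson structure, the vector field $V'$ has a unique zero $x'$
in a fixed neighborhood of $x$, and this zero is non-degenerate. The new return
map sends $x'$ to a zero of $V'$ in the same neighborhood, so it fixes $x'$.

We take $\cU=\cU_1$.

\smallskip
a) The intersection of all the $\cU_N$ is residual in $\cU$, and its elements have
infinitely many simple circles. At a point of a simple circle, the isotropy Lie
algebra is $\R\ltimes\R^{m+1}$, where $\R$ acts with the eigenvalues
$e_0,\dots,e_m$ of $DV$. These are non-zero, and close to
$0,\lambda_1,\dots,\lambda_m$. Hence $e_i+e_j\neq0$ for $i\neq j$. So $\R$ acts
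invertibly on $\R^{m+1}$ and on $\bigwedge^2\R^{m+1}$, which gives
$H^2(\mathfrak g,\R)=0$. The point is stable by Theorem \ref{known}.

\smallskip
b) Let $\pi\in\cU$. Then $f$ has a simple zero, and it is flat at $s_0$. So there
is a point $s_1$ at which $f$ is flat, but near which it does not vanish
identically. Near $x_1=(s_1,\gamma(s_1))$, in the coordinates $(t,s,v)$, the
coefficients of $\pi$ generate the ideal $(v_1,\dots,v_m,f(s))$. The set
$\Sing(\pi)$ is contained in the surface $\{v=0\}$, and it is not a neighborhood
of $x_1$ in that surface. Therefore it is not the germ of a smooth surface.

The Poisson structure $\partial_t\wedge(V-f(s)\partial_s)$ has the same Taylor
series as $\pi$ at $x_1$, and its singular set is the surface $\{v=0\}$. So the
two germs are not isomorphic.

Finally, suppose that the coefficients of $\pi$ are analytic in some coordinates
at $x_1$. Their Taylor series generate the formal ideal $(v_1,\dots,v_m)$. Choose
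$m$ of them with independent differentials. These generate the same formal ideal,
and they define an analytic surface. On this surface the other coefficients are
flat at $x_1$, hence zero near $x_1$. So $\Sing(\pi)$ is the germ of a smooth
surface, which is a contradiction. \qed

\begin{rmk}
{\bf a)} For $\pi$ in the residual set above, the simple zeros of $f$ accumulate
at some $s_1$, where $f$ is flat by Rolle's theorem. The point
$(s_1,\gamma(s_1))$ is stable, being a limit of stable points. Its Taylor series
is that of $\partial_t\wedge(V-f\partial_s)$, whose zeros all disappear when
$\varepsilon\,\partial_t\wedge\partial_s$ is added. So no sufficient condition on
Taylor series can detect all the stable points of a generic Poisson structure.

\smallskip
\noindent{\bf b)} The singular points constructed here have a non-zero linear
part. We do not know whether there is a non-empty open set of Poisson structures
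all of which are flat at some point.
\end{rmk}

\subsection{The case of Lie algebroids}

We denote the anchor by $\#$. We will use the smooth Levi decomposition of Monnier
and Zung (\cite{MZ04}, Theorem 1.2), which reads as follows. Let $p$ be a singular
point of a smooth Lie algebroid, and let $\mathfrak s$ be a compact semisimple
subalgebra of the isotropy algebra at $p$. Then there are local coordinates and a
local trivialization in which the constant sections with values in $\mathfrak s$
have linear anchors, and their brackets with all constant sections are constant.

\medskip
\noindent{\bf Proof of Theorem \ref{alg}:}

\noindent Let $S=\R^4$ be the standard representation of $\su$, with an invariant
symplectic form $\varpi$. The Lie algebra $\mathfrak k=\su\ltimes S$ is perfect.
Write $\R^8=\R e\oplus\su\oplus S$.

Choose a function $c\not\equiv0$ and a vector field $V_0\not\equiv0$, with
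disjoint compact supports in ${\rm int}\,B$. Our model has $\#e=V_0$, and $\#=0$
on $\su\oplus S$. The section $e$ commutes with the constant sections, and the
other brackets are those of $\mathfrak k$, except that
$$[w,w']=c\,\varpi(w,w')\,e\qquad(w,w'\in S).$$
Near each point, this is either a bundle of Lie algebras or an action algebroid of
$\R\oplus\mathfrak k$. We let $\cal A$ be a small $C^2$-neighborhood of this
structure, and we consider any element of $\cal A$.

\smallskip
b) Let $B_0$ be a closed ball on which $c$ does not vanish. Over $B_0$, the
bracket of constant sections is a surjective map $\bigwedge^2\R^8\to\R^8$, with a
uniformly bounded right inverse. The identity $\#[w,w']=[\#w,\#w']$ then gives
$$|\#_x|\leq{\rm const}\cdot\|D\#\|_{C^0(B_0)}\,|\#_x|\qquad (x\in B_0).$$
Since the anchor is $C^1$-small on $B_0$, it vanishes there. On the other hand, it
does not vanish identically on ${\rm int}\,B$. So the interior of $\{\#=0\}$ has a
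boundary point $p$ in ${\rm int}\,B$. This is the required point.

\smallskip
a) The isotropy algebra at $p$ is close to one of the brackets on $\R^8$ which
occur in the model, and these form a compact family. Semisimple subalgebras and
their representations persist under small changes of the bracket \cite{PR67}. So
the isotropy algebra contains a copy of $\su$, under which it decomposes as
$\R e\oplus\su\oplus S$. We apply the Levi decomposition to this copy.

The anchors of the sections in $\su$ are linear and flat at $p$, hence zero. As
$S=[\su,S]$, the anchor vanishes on $S$ too. Put $V=\#e$, which is flat at $p$.
The structure functions are $SU(2)$-equivariant at each point. Using the center of
$SU(2)$, we get
$$[e,\su]=0,\qquad[e,S]\subset S,\qquad[S,S]\subset\R e\oplus\su .$$

On the open set $G=\{V\neq0\}$, the kernel of the anchor is $\su\oplus S$. It is
therefore a Lie algebra at each point of $G$. There is no semisimple Lie algebra
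of dimension 7, so its radical is a non-zero submodule which does not contain
$\su$. Hence the radical is $S$, and $[S,S]\subset S\cap\su=0$. Thus, over $G$,
the kernel is the constant bundle $G\times\mathfrak k$. The section $e$ acts on it
as $V$ plus a field of derivations of $\mathfrak k$.

It follows that over $G$ we may replace $V$ by any other vector field, keeping the
structure functions, and still have a Lie algebroid. We replace it by
$$V'=(1-\chi_\eta)V+\xi .$$
Here $\chi_\eta(x)=\chi((x-p)/\eta)$, where $\chi$ has compact support and equals
1 near $0$. The vector field $\xi$ has compact support in the set
$G\cap{\rm int}\{\chi_\eta=1\}$, which is open and non-empty. Nothing has changed
on the interior of $\{V=0\}$. So the axioms hold on a dense set, and hence
everywhere. Since $V$ is flat at $p$, the new structure is $\cinf$-close to the
old one when $\eta$ and $\xi$ are small. We choose $\xi$ with $N$ non-degenerate
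zeros.

At such a zero $x$, the isotropy algebra is $\mathfrak g=\R\ltimes\mathfrak k$. On
$T_xM$, the perfect algebra $\mathfrak k$ acts trivially and $e$ acts invertibly.
Therefore
$$H^0(\mathfrak g,T_xM)=H^1(\mathfrak g,T_xM)=0 .$$
The first condition says that the derivative of the anchor at $x$ is injective, so
$x$ is an isolated singular point. The second one implies that $x$ is stable, by
Theorem \ref{known}. Both conditions remain true at the nearby singular points of
close structures, by semicontinuity. Thus the structures having at least $N$ such
points in ${\rm int}\,B$ form an open dense subset of $\cal A$. It remains to
intersect these subsets over all $N$. \qed

\section{Examples}\label{examples}

\subsection{Dimension 2}

On a surface, a generic Poisson structure is transverse to the zero section. Its
singular set is a locally finite union of curves, along which it is locally
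isomorphic to $x\,\partial_x\wedge\partial_y$. So the condition $n\geq3$ in
Theorem \ref{main} is sharp.

\subsection{Dimension 3}

The mechanism is already visible in the family
$$\pi=\big(\partial_\theta+y(s)\partial_s\big)\wedge
\big(u\,\partial_u+f(s)\partial_s\big)$$
on $S^1\times S^1\times\R$. The Jacobi identity reads $yf'=y'f$. Suppose that $y$
vanishes on an arc, but not identically. Then $f$ is arbitrary on that arc, while
it is a constant multiple of $y$ on each component of $\{y\neq0\}$. So $f$ is flat
at the ends of the maximal arc on which $y$ vanishes. The disc $\Delta$ is what
forces this picture to persist under arbitrary Poisson perturbations.

For $n=3$, the points of Theorem \ref{main} b) are the {\sl exclusive saddle-node
$V$-singularities} of \cite{DZh01}, which appear there as degenerations of
infinite codimension.

On an oriented 3-manifold, Poisson structures correspond to integrable 1-forms.
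Theorem \ref{main} thus gives an open set of integrable 1-forms whose generic
element has infinitely many Kupka circles in a ball. Each of these circles has a
non-degenerate transversal type.

\subsection{Flat singular points}

The set $\cU$ is defined by conditions on $\pi|_B$, and it contains a structure
$\pi_1$ supported in ${\rm int}\,B$. The sets $\varepsilon\,\cU$, for
$\varepsilon>0$, also satisfy the conclusions of Theorem \ref{main}. If $\pi$
vanishes on a ball $B$, then $\pi+\varepsilon\pi_1\in\varepsilon\,\cU$. So such
open sets accumulate on every Poisson structure which vanishes on a non-empty open
set. In dimension 3, Poisson structures can be multiplied by cut-off functions,
and the same is true of every Poisson structure which is flat at one point.

\section{Application: topological stability}\label{application}

We say that $\pi$ is {\sl topologically stable} if, for each $\cinf$-close Poisson
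structure $\pi'$, some homeomorphism of $M$ sends the leaves of $\pi$ to those of
$\pi'$. Such a homeomorphism sends $\Sing(\pi)$ onto $\Sing(\pi')$. On a compact
oriented surface, the topologically stable structures are dense \cite{R02}. In
higher dimensions, even the homeomorphism type of the singular set may be
impossible to stabilize.

\begin{prop}
Let $\cU$ be the open set of Theorem \ref{main}. In every $\cinf$-neighborhood of
any $\pi\in\cU$, there are uncountably many Poisson structures whose singular sets
are pairwise non-homeomorphic. In particular, no element of $\cU$ is topologically
stable.
\end{prop}

\pf The interval $(0,1)$ contains uncountably many pairwise non-homeomorphic
countable compact sets $F$, for instance one for each countable Cantor--Bendixson
rank. The spaces $S^1\times F$ are pairwise non-homeomorphic too, since $F$ is the
space of components of $S^1\times F$.

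Each $F$ is the zero set of a smooth function on $[0,1]$. By Proposition
\ref{insert}, $S^1\times F$ occurs as a compact open subset of $\Sing(\pi')$, for
some $\pi'$ in the given neighborhood. But a second countable space has only
countably many compact open subsets. So countably many homeomorphism types of
singular sets cannot account for all the sets $F$. \qed

\end{document}
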